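\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hi}{\mathcal H}
\newcommand{\PP}{\mathscr P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The chromatic number of the hyperbolic plane]{The chromatic number of the hyperbolic plane and of Damek-Ricci spaces at large distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hadwiger-Nelson problem asks how many colours are needed to colour the Euclidean plane so that points at a prescribed distance $d$ receive different colours. On the hyperbolic plane the answer $\chi(\mathbb H^2,d)$ may depend on $d$, and Kahle and Kloeckner asked whether it remains bounded. We show that it does not, and determine its order of growth:
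\begin{equation*}
\chi(\mathbb H^2,d)\asymp \frac{d}{\log d}\:,\quad\text{as } d\to\infty\:.
\end{equation*}
No measurability of the colour classes is assumed. The same order is obtained on every Damek-Ricci space, and for the measurable and the fractional chromatic numbers. The lower bound combines a sharp density estimate for measurable sets avoiding the distance $d$ with a transference from arbitrary colourings to measurable ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a metric space and $d>0$. Join two points of $X$ by an edge when their distance is exactly $d$, and let $\chi(X,d)$ be the chromatic number of the resulting graph. When $X$ is a Riemannian manifold, requiring the colour classes to be Lebesgue measurable defines the measurable chromatic number $\chi_m(X,d)\ge \chi(X,d)$. The determination of $\chi(\R^2,d)$ is the classical Hadwiger-Nelson problem. By scaling, this number does not depend on $d$. It is at most $7$, and de Grey \cite{dG} showed that it is at least $5$.

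The hyperbolic plane $\HH^2$, of curvature $-1$, admits no such scaling. Kahle \cite{Kahle} and Kloeckner \cite{Kl} raised the following question:
\begin{center}
\emph{Is $\chi(\HH^2,d)$ bounded independently of $d$? If not, how fast does it grow?}
\end{center}
Kloeckner gave an upper bound that is linear in $d$, and Parlier-Petit \cite{PP} improved the constant. In the other direction, the Moser spindle gives $\chi(\HH^2,d)\ge4$ for all $d$, and Exoo-Ismailescu \cite{EI} found a value of $d$ with $\chi(\HH^2,d)\ge 5$. DeCorte-Golubev \cite{DG} used spherical functions to prove that $\chi_m(\HH^2,d)\ge6$ for large $d$. To our knowledge, no better lower bounds were available, so that the question was open even for measurable colourings. The discrete model is better understood: Bousquet, Esperet, Harutyunyan and de Joannis de Verclos \cite{BEHJ} proved that for a regular tree of fixed degree at least three and even $d$, the chromatic number has order $d/\log d$.

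In this article we answer the question, in the generality of Damek-Ricci spaces. As in \cite{Dewan}, the real hyperbolic spaces $\HH^n$, $n\ge2$, are counted as degenerate members of this class, which then contains all rank one symmetric spaces of noncompact type.

\begin{theorem}\label{thm1}
There are absolute constants $c,d_0>0$ with the following property. For every Damek-Ricci space $S$, and in particular for $S=\HH^2$, there is a constant $C_S$ such that
\begin{equation*}
c\,\frac{d}{\log d}\:\le\:\chi(S,d)\:\le\:\chi_m(S,d)\:\le\: C_S\,\frac{d}{\log d}\:,\quad\text{for all } d\ge d_0\:.
\end{equation*}
\end{theorem}

The upper bound is obtained by adapting the colouring of trees in \cite{BEHJ}. Since every $S$ contains an isometric copy of $\HH^2$, the lower bound is a statement about the plane. We prove it in two steps.

The ordered pairs of points of $\HH^2$ at distance $d$ form a $3$-dimensional manifold $\mathscr M_d$. We call a measurable set $E\subset\HH^2$ \emph{essentially independent} if $(E\times E)\cap\mathscr M_d$ is a null set in $\mathscr M_d$. The first step is a density estimate for such sets, which we state in the upper half plane model.

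\begin{theorem}\label{thm2}
There are absolute constants $C,d_0>0$ such that the following holds. Let $d\ge d_0$, let $M=\lfloor d/2\rfloor$ and let $L>200e^d$ be a power of $2$. Then every essentially independent set $E\subset\HH^2$ satisfies
\begin{equation*}
\frac1{LM}\int_0^M\!\!\int_0^L \one_E(x,e^s)\:dx\:ds\:\le\: C\,\frac{\log d}{d}\:.
\end{equation*}
\end{theorem}

The analytic idea behind Theorem \ref{thm2} has a parallel in Dewan's work \cite{Dewan} on the Schr\"odinger maximal function. There one localizes to an annulus, on which the spherical function $\varphi_\lambda$ is a sum of two pure oscillations up to an error, and exploits the oscillation by a one-dimensional $TT^*$ argument. The outcome is the Riesz energy
\begin{equation}\label{riesz}
\iint \frac{h(x)\,\overline{h(x')}}{|x-x'|^{1/2}}\:dx\:dx'\:,
\end{equation}
which is then bounded by Pitt's inequality. The oscillation of $\varphi_\lambda$ suggests a smoothing effect for the average over circles of radius $d$, whose multiplier is $\varphi_\lambda(d)$. We localize to a pair of horocyclic strips. The Fourier transform along the horocycles turns the kernel into a sum of two pure oscillations, and $TT^*$ gives a bound in terms of (\ref{riesz}), uniformly in $d$. The new point is how this energy is controlled. On each horocyclic section of $E$ and at each scale, we choose a weight of small energy, and we show that the sum of these (truncated) energies over all scales is controlled by the logarithm of the density.

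The second step removes the measurability assumption, and it is valid for every $d$.

\begin{theorem}\label{thm3}
For every $d>0$, the chromatic number $\chi(\HH^2,d)$ equals the least number of essentially independent sets that cover $\HH^2$.
\end{theorem}

Here we use that $\HH^2$ is a Damek-Ricci space, namely the $ax+b$ group. Unlike the full isometry group, this group is amenable as a discrete group. A colouring therefore produces a unitary representation of it, in general a discontinuous one. We show that the discontinuous part of the representation can be discarded, for two reasons:
\begin{itemize}
\item Averaging over dilations close to the identity removes all of it, except for the vectors whose spectral measure under translations is absolutely continuous on the Bohr compactification of $\R$.
\item On those vectors a second $TT^*$ argument applies. It relies on the same mixed derivative of the phase as the first one.
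\end{itemize}

The proof also bounds the fractional chromatic number. Let $\chi_f(S,d)\le\chi(S,d)$ be the supremum of the fractional chromatic numbers of the finite subgraphs.

\begin{corollary}\label{cor1}
For every Damek-Ricci space $S$, one has $\chi_f(S,d)\asymp d/\log d$ as $d\to\infty$.
\end{corollary}

\begin{remark}
Theorem \ref{thm2} is sharp up to the constant, by the upper bound in Theorem \ref{thm1}.
\end{remark}

\begin{remark}
Several ingredients have a history. The use of energies to find a prescribed distance goes back to Mattila-Sj\"olin \cite{MS}, and our weights are built by the recursion for capacities on trees (see Lyons \cite{Ly}). Spectral methods were applied to non-measurable colourings by Davies \cite{Davies}. To our recollection, a Euclidean analogue of Theorem \ref{thm3} has been announced in a 2026 preprint of OpenAI, with the same outer scheme (amenability, followed by projection onto the continuous vectors) and with a rigidity theorem for rotations at its core. We have not been able to consult that preprint. We claim no originality for the outer scheme, and we use no result from it.
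\end{remark}

Section $2$ collects the background and the oscillatory integral estimate. The upper bound in Theorem \ref{thm1} is proved in section $3$, and Theorem \ref{thm2} in section $4$. In section $5$ we prove Theorem \ref{thm3}, and deduce the lower bound in Theorem \ref{thm1} and Corollary \ref{cor1}. Section $6$ lists some questions that remain.

We write $f_1\lesssim f_2$ if $f_1\le Cf_2$ for a constant $C$, and $f_1\asymp f_2$ if $f_1\lesssim f_2\lesssim f_1$. In sections $2$ and $4$ the implicit constants are absolute. The indicator function of a set $E$ is $\one_E$, and the Lebesgue measure of $E\subset\R$ is $|E|$.

\section{Preliminaries}

\subsection{Fourier Analysis on $\R$ and on its Bohr compactification}
We set $\tilde h(\xi)=\int_\R h(x)e^{-ix\xi}\,dx$ and
\begin{equation*}
\|h\|^2_{\dot H^\beta}:=\frac1{2\pi}\int_\R|\xi|^{2\beta}\,|\tilde h(\xi)|^2\:d\xi\:.
\end{equation*}
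For $\beta=-1/4$ this is a constant multiple of (\ref{riesz}). Note that $\one_{[0,1)}\in\dot H^{1/4}$.

Unitary representations are \emph{not} assumed to be continuous in this article. A vector is called \emph{continuous} if its orbit map is norm continuous. The continuous vectors form a closed invariant subspace.

Let $\PP_\eps$ be the set of finitely supported probability measures on $(-\eps,\eps)$. For a unitary representation $(U_s)_{s\in\R}$ of $\R$ and $\nu\in\PP_\eps$, we write $U(\nu)=\int U_s\,d\nu(s)$. The following fact goes back to de Leeuw-Glicksberg \cite{dLG}.

\begin{lemma}\label{averaging}
Given a vector $v$, let $C_\eps(v)$ be the closure of $\{U(\nu)v:\nu\in\PP_\eps\}$. Then $\bigcap_{\eps>0}C_\eps(v)$ contains a continuous vector.
\end{lemma}

\begin{proof}
Let $v_\eps$ be the element of least norm in the closed convex set $C_\eps(v)$. Then
\begin{equation}\label{leastnorm}
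\|u-v_\eps\|^2\le\|u\|^2-\|v_\eps\|^2\:,\quad\text{for all } u\in C_\eps(v)\:.
\end{equation}
As $\eps\downarrow0$ the sets decrease, so $\|v_\eps\|$ increases to a finite limit. By (\ref{leastnorm}), $v_\eps$ converges to some $v_*\in\bigcap_\eps C_\eps(v)$. If $|s|<\eps/2$, then $U_sv_*\in U_sC_{\eps/2}(v)\subset C_\eps(v)$. Applying (\ref{leastnorm}) to $U_sv_*$ and to $v_*$, we get
\begin{equation*}
\|U_sv_*-v_*\|\le2\left(\|v_*\|^2-\|v_\eps\|^2\right)^{1/2}.
\end{equation*}
The right side tends to $0$ with $\eps$.
\end{proof}

Let $\Gamma$ be the compact group of all homomorphisms $\gamma$ from $\R$ to the unit circle, and let $m$ be its Haar probability measure. Measures on $\Gamma$ are understood to be finite Radon measures. Such a measure $\mu$ is determined by its transform $\widehat\mu(x)=\int\gamma(x)\,d\mu(\gamma)$, and $\widehat m=\one_{\{0\}}$. The continuous characters form a $\sigma$-compact subgroup $\Gamma_c$, with $m(\Gamma_c)=0$.

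Let $(T_x)_{x\in\R}$ be a unitary representation of $\R$. By the spectral theorem for the discrete group $\R$ (see \cite[Chapter 4]{Fo}), $T_x=\int\gamma(x)\,d\Pi(\gamma)$ for a regular projection valued measure $\Pi$ on $\Gamma$. The spectral measure of a vector $v$ is $\mu_v=\langle\Pi(\cdot)v,v\rangle$. By Bochner's theorem, $v$ is continuous if and only if $\mu_v$ is carried by $\Gamma_c$.

Suppose that $v_1,\dots,v_k$ are vectors with $\mu_{v_i}\ll\lambda$ for all $i$. The densities of the measures $\langle\Pi(\cdot)v_i,v_j\rangle$ form a positive semidefinite matrix $\lambda$-almost everywhere. Taking its square root, we obtain Borel maps $v_i(\cdot):\Gamma\to\C^k$ such that
\begin{equation}\label{fibres}
\langle T_xv_i,v_j\rangle=\int_\Gamma\gamma(x)\,\langle v_i(\gamma),v_j(\gamma)\rangle\:d\lambda(\gamma)\:,\qquad |v_i(\gamma)|^2=\frac{d\mu_{v_i}}{d\lambda}(\gamma)\:.
\end{equation}

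We shall also need the Hilbert space $\mathcal K$ of half-densities on $\Gamma$ (compare \cite{Kak}). Its elements are the symbols $f\sqrt\lambda$ with $f\in L^2(\lambda)$, normed by $\|f\|_{L^2(\lambda)}$, where $f\sqrt\lambda$ is identified with $f\,(d\lambda/d\lambda')^{1/2}\sqrt{\lambda'}$ whenever $\lambda\ll\lambda'$. Any countably many elements lie in a single $L^2(\lambda)$, so $\mathcal K$ is complete. By (\ref{fibres}) and the Cauchy-Schwarz inequality,
\begin{align}
|\langle T_xv,v'\rangle|&\le\langle\sqrt{\mu_v},\sqrt{\mu_{v'}}\rangle_{\mathcal K}\:,\label{hellinger}\\
|\widehat\mu(x)-\widehat{\mu'}(x)|&\le\|\sqrt\mu-\sqrt{\mu'}\|_{\mathcal K}\:\|\sqrt\mu+\sqrt{\mu'}\|_{\mathcal K}\:.\label{variation}
\end{align}
For $s\in\R$, the automorphism $\gamma\mapsto\gamma(e^{-s}\,\cdot)$ of $\Gamma$ preserves $m$ and $\Gamma_c$. We denote the image of $\mu$ under it by $\mu^s$, so that $\widehat{\mu^s}(x)=\widehat\mu(e^{-s}x)$. These automorphisms induce a unitary representation of $\R$ on $\mathcal K$, which sends $\sqrt\mu$ to $\sqrt{\mu^s}$.

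\subsection{Damek-Ricci spaces and the hyperbolic plane}
We refer to \cite{ADY} for the following facts. Let $N$ be an $H$-type group, with Lie algebra $\mathfrak v\oplus\mathfrak z$ and centre $\mathfrak z\neq0$. The Damek-Ricci space $S=N\rtimes\R^+$ has the group law
\begin{equation*}
(X,Z,a)(X',Z',a')=\left(X+\sqrt aX',\:Z+aZ'+\tfrac{\sqrt a}2[X,X'],\:aa'\right),
\end{equation*}
and carries its standard left-invariant metric. The case $\mathfrak v=0$ gives the real hyperbolic spaces. We put $Q=\frac12\dim\mathfrak v+\dim\mathfrak z\ge1$. If $n,n'\in N$ and $n^{-1}n'=(X,Z)$, then the distance $r$ between $(n,a)$ and $(n',a')$ is given by
\begin{equation}\label{distance}
4aa'\cosh^2(r/2)=\left(a+a'+\tfrac14|X|^2\right)^2+|Z|^2\:.
\end{equation}
The function $\varrho(n,n')=(|X|^4/16+|Z|^2)^{1/4}$ is a left-invariant metric on $N$ \cite{Cy}, and the Haar measure of a $\varrho$-ball of radius $R$ is proportional to $R^{2Q}$. From (\ref{distance}) we read off that
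\begin{equation}\label{gauge}
\max\left\{\varrho(n,n')^2,\:a+a'\right\}\:\le\:2\sqrt{aa'}\cosh(r/2)\:\le\:\varrho(n,n')^2+a+a'\:.
\end{equation}

For a unit vector $Z_0\in\mathfrak z$, (\ref{distance}) shows that $(x,y)\mapsto(0,xZ_0,y)$ embeds the upper half plane $\HH^2$ isometrically in $S$. We identify $\HH^2$ with the group
\begin{equation*}
B=\R\rtimes\R^+\:,\qquad (x,y)(x',y')=(x+yx',yy')\:,
\end{equation*}
with identity $o=(0,1)$. Left translations are isometries. The points $(x,e^s)$ and $(x',e^{s'})$ are at distance $d$ exactly when $|s-s'|\le d$ and $|x-x'|=D(s,s')$, where
\begin{equation}\label{phase}
D(s,s'):=\left(2e^{s+s'}\cosh d-e^{2s}-e^{2s'}\right)^{1/2}.
\end{equation}
We have $D(s+h,s'+h)=e^hD(s,s')$, and differentiation gives
\begin{equation}\label{mixed}
\partial_s\partial_{s'}D(s,s')=\frac{e^{2(s+s')}\sinh^2d}{D(s,s')^3}>0\:,\quad\text{for } |s-s'|<d\:.
\end{equation}
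For $|t|<d$ let $g_t:=(D(0,t),e^t)\in B$, so that
\begin{equation*}
(x,e^s)\,g_t=\left(x+D(s,s+t),\:e^{s+t}\right).
\end{equation*}
The two charts $(z,t)\mapsto(z,zg_t)$ and $(z,t)\mapsto(zg_t,z)$ cover $\mathscr M_d$ up to a null set. Hence $E$ is essentially independent if and only if
\begin{equation}\label{essind}
\one_E(z)\,\one_E(zg_t)=0\:,\quad\text{for almost every }(z,t)\in B\times(-d,d)\:.
\end{equation}
This property is not affected by changing $E$ on a null set.

\subsection{An oscillatory integral estimate}
Let $M=\lfloor d/2\rfloor$ and $I_j=[j,j+1]$. For an integer $i\ge0$, let $L_i$ be the least power of $2$ with $L_i\ge100\,e^{(i+d)/2}$. The next lemma is a case of H\"ormander's estimate \cite{Ho}. We include the proof because the uniformity in $d$ is essential.

\begin{lemma}\label{oscillatory}
Let $d$ be larger than an absolute constant, let $0\le j,j'<M$, and set $\theta=D/L_{j+j'}$. Then $0<\theta\le1/10$ on $I_j\times I_{j'}$. For real functions $F\in L^2(I_j\times\R)$ and $G\in L^2(I_{j'}\times\R)$, the form
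\begin{equation*}
\mathscr B(F,G):=\int_{I_j}\int_{I_{j'}}\int_\R F(s,x)\,G(s',x+\theta(s,s'))\:dx\:ds'\:ds
\end{equation*}
satisfies
\begin{equation*}
|\mathscr B(F,G)|\lesssim\left(\int_{I_j}\|F(s,\cdot)\|^2_{\dot H^{-1/4}}\,ds\right)^{1/2}\left(\int_{I_{j'}}\|G(s',\cdot)\|^2_{\dot H^{-1/4}}\,ds'\right)^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
By (\ref{phase}),
\begin{equation*}
\theta(s,s')=\frac{e^{(s+s'+d)/2}}{L_{j+j'}}\left(1+e^{-2d}-e^{s-s'-d}-e^{s'-s-d}\right)^{1/2}.
\end{equation*}
The last factor is at most $1$, so $\theta\le e/100$ on $I_j\times I_{j'}$. On $I_j\times[j'-1,j'+2]$ we have $|s-s'|\le d/2+1$, so this factor is $1+O(e^{-d/2})$ in the $C^4$ norm. On this rectangle, therefore, $\|\theta\|_{C^4}\lesssim1$ and $\partial_s\partial_{s'}\theta\asymp1$.

For $\xi\ne0$, let $K_\xi h(s')=\int_{I_j}e^{i\xi\theta(s,s')}h(s)\,ds$. Fix a smooth function $\psi\ge\one_{[0,1]}$ supported in $(-1,2)$. Then
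\begin{equation*}
\|K_\xi h\|^2_{L^2(I_{j'})}\le\int_{I_j}\int_{I_j}h(s_1)\overline{h(s_2)}\int_\R e^{i\xi(\theta(s_1,s')-\theta(s_2,s'))}\psi(s'-j')\:ds'\:ds_1\:ds_2\:.
\end{equation*}
The function $s'\mapsto(\theta(s_1,s')-\theta(s_2,s'))/(s_1-s_2)$ is bounded in $C^3$ and has derivative $\asymp1$. Two integrations by parts show that the inner integral is $O((1+|\xi||s_1-s_2|)^{-2})$. By Schur's test, $K_\xi:L^2(I_j)\to L^2(I_{j'})$ has norm $\lesssim|\xi|^{-1/2}$. Finally, Plancherel's theorem in $x$ gives
\begin{equation*}
\mathscr B(F,G)=\frac1{2\pi}\int_\R\int_{I_{j'}}K_\xi\Big(\overline{\tilde F(\cdot,\xi)}\Big)(s')\:\tilde G(s',\xi)\:ds'\:d\xi\:,
\end{equation*}
and the lemma follows from the Cauchy-Schwarz inequality.
\end{proof}

\section{A colouring of Damek-Ricci spaces}

We cut $S$ into cells that contain no edge, in such a way that each cell is adjacent to few cells at its own height or above. The cells are then coloured greedily from the top down.

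\begin{proof}[Proof of the upper bound in Theorem \ref{thm1}]
Put $\ell=(\log d)/(2Q)$. Since $Q\ge1$, we have $\cosh(\ell/2)\le\frac12\cosh(d/2)$ once $d$ exceeds an absolute constant. For $j\in\Z$, let
\begin{equation*}
R_j:=\tfrac12\left(e^{j\ell}\cosh(d/2)\right)^{1/2}.
\end{equation*}
Choose a maximal $R_j$-separated subset $N_j$ of $(N,\varrho)$. Partition $N$ into Borel sets $V_{j,p}$, $p\in N_j$, with $V_{j,p}$ contained in the open ball of radius $R_j$ about $p$. The \emph{cells of level $j$} are the sets $V_{j,p}\times[e^{j\ell},e^{(j+1)\ell})$. Together, the cells of all levels form a countable Borel partition of $S$.

No cell contains an edge. Indeed, if $(n,a)$ and $(n',a')$ are at distance $d$ and both lie at level $j$, then (\ref{gauge}) gives
\begin{equation*}
\varrho(n,n')^2\ge2\sqrt{aa'}\left(\cosh(d/2)-\cosh(\ell/2)\right)\ge e^{j\ell}\cosh(d/2)=4R_j^2\:,
\end{equation*}
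whereas $\varrho(n,n')<2R_j$ within a cell.

Call two cells adjacent if an edge joins them. Suppose that the cells indexed by $(j,p)$ and $(j',p')$ are adjacent, with $j'\ge j$, and let $(n,a)$, $(n',a')$ be the ends of such an edge. By (\ref{gauge}) we have $|\log(a'/a)|\le d$, so that $j'-j\le d/\ell+1$, and
\begin{equation*}
\varrho(n,n')^2\le2e^{(j+j'+2)\ell/2}\cosh(d/2)=8\,e^{(2+j-j')\ell/2}R_{j'}^2\:.
\end{equation*}
Hence $\varrho(p,p')\le\kappa R_{j'}$, where $\kappa=2+3e^{(2+j-j')\ell/4}$. A comparison of volumes shows that, for given $j,p,j'$, at most $(2\kappa+1)^{2Q}$ points $p'\in N_{j'}$ have this property. This number is $O_Q(e^{Q\ell})$ for $j'\in\{j,j+1\}$, and it is $O_Q(1)$ for $j'\ge j+2$. Thus each cell is adjacent to at most
\begin{equation*}
k=O_Q\left(e^{Q\ell}+d/\ell\right)=O_Q(d/\log d)
\end{equation*}
cells of the same or of a higher level.

Any finite family of cells can now be properly coloured with $k+1$ colours, by treating the cells in decreasing order of level. By the de Bruijn-Erd\H os theorem \cite{dBE}, a graph is $(k+1)$-colourable as soon as all its finite subgraphs are. So the whole family of cells can be coloured in this way. Giving each point the colour of its cell yields a proper colouring of $S$ with Borel colour classes.
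\end{proof}

\section{Results for measurable sets}

This section contains the proof of Theorem \ref{thm2}. We begin with two lemmas about a single measurable set $Y\subset[0,L)$, where $L>1$ is a power of $2$.

Let $\mathscr D$ be the family of dyadic intervals $J\subset[0,L)$ with $|J|\ge1$, and let $u(J)=|Y\cap J|/|J|$. For $f\in L^2(J)$, we define a dyadic substitute for the Riesz energy by
\begin{equation*}
\mathscr E_J(f):=\sum_{l=0}^\infty\left(\frac34\right)^l\frac1{|J|}\int_J|\mathbb E_{l+1}f-\math{E}_lf|^2\:dx\:,
\end{equation*}
where $\mathbb E_l$ averages over the dyadic subintervals of $J$ of length $2^{-l}|J|$.

Next we define numbers $r(J)\in[0,\infty]$ recursively, with the conventions $1/0=\infty$ and $1/\infty=0$. If $|J|=1$, then $1+r(J)=1/u(J)$. If $|J|>1$ and $J_\pm$ are the halves of $J$, then
\begin{equation}\label{recursion}
\frac1{1+r(J)}=\frac{c_++c_-}2\:,\quad\text{where } c_\pm:=\frac1{1+\frac34r(J_\pm)}\:.
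\end{equation}
Observe that $r(J)<\infty$ if and only if $u(J)>0$.

\begin{lemma}\label{weights}
Let $J=[x_J,x_J+|J|)\in\mathscr D$ satisfy $u(J)>0$. There is a non-negative $f_J\in L^2(\R)$, vanishing outside $Y\cap J$, such that the function $h(x)=f_J(x_J+|J|x)-\one_{[0,1)}(x)$ satisfies
\begin{equation*}
\|h\|^2_{\dot H^{-1/4}}\lesssim r(J)\:.
\end{equation*}
\end{lemma}

\begin{proof}
We construct $f_J$ with mean $1$ on $J$ and with $\mathscr E_J(f_J)\le r(J)$. For $|J|=1$, take $f_J=\one_{Y\cap J}/u(J)$. By orthogonality, $\mathscr E_J(f_J)\le\int_J|f_J-1|^2=r(J)$. For $|J|>1$, take
\begin{equation*}
f_J=p_+f_{J_+}+p_-f_{J_-}\:,\qquad p_\pm:=c_\pm\,(1+r(J))\:.
\end{equation*}
A half with $u(J_\pm)=0$ has $p_\pm=0$, and it is omitted from this sum and from the next one. Since $p_++p_-=2$, the mean of $f_J$ is $1$. The term $l=0$ of the energy equals $\frac12(p_+^2+p_-^2)-1$, so by induction
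\begin{equation*}
1+\mathscr E_J(f_J)\le\frac12\sum_\pm p_\pm^2\left(1+\tfrac34r(J_\pm)\right)=\frac12\sum_\pm p_\pm\,(1+r(J))=1+r(J)\:.
\end{equation*}

Now write $h=\sum_{l\ge0}h_l$, where $h_l=\mathbb E_{l+1}h-\mathbb E_lh$ are the dyadic martingale differences on $[0,1)$. The primitive of $h_l$ vanishes at all multiples of $2^{-l}$, and hence $\|h_l\|_{\dot H^{-1}}\le2^{-l}\|h_l\|_2$. H\"older's inequality gives $\|h_l\|_{\dot H^{-1/4}}\le2^{-l/4}\|h_l\|_2$. As $2^{-1/2}<3/4$, we conclude that
\begin{equation*}
\|h\|_{\dot H^{-1/4}}\le\sum_{l\ge0}2^{-l/4}\|h_l\|_2\lesssim\Big(\sum_{l\ge0}(3/4)^l\|h_l\|_2^2\Big)^{1/2}=\mathscr E_J(f_J)^{1/2}.\qedhere
\end{equation*}
\end{proof}

The second lemma says that these energies can be large only at logarithmically many scales, on average over the points of $Y$.

\begin{lemma}\label{packing}
With the convention $0\log(1/0)=0$, we have
\begin{equation*}
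\sum_{J\in\mathscr D,\:|J|<L}|Y\cap J|\,\min\{1,r(J)\}\:\le\:8\,|Y|\log\frac L{|Y|}\:.
\end{equation*}
\end{lemma}

\begin{proof}
Throughout, we only consider intervals with $u(J)>0$. Set
\begin{equation*}
\Phi(J):=|Y\cap J|\,\log\frac1{u(J)(1+r(J))}\:.
\end{equation*}
Then $\Phi(J)=0$ when $|J|=1$, and $\Phi([0,L))\le|Y|\log(L/|Y|)$. Let $|J|>1$. The weights $u(J_\pm)/(2u(J))$ add up to $1$, so the concavity of the logarithm and (\ref{recursion}) give
\begin{equation*}
\sum_\pm\frac{u(J_\pm)}{2u(J)}\log\frac{c_\pm}{u(J_\pm)}\le\log\frac{c_++c_-}{2u(J)}=\log\frac1{u(J)(1+r(J))}\:.
\end{equation*}
After multiplication by $|Y\cap J|$, this reads
\begin{equation*}
\sum_\pm|Y\cap J_\pm|\,\log\frac{1+r(J_\pm)}{1+\frac34r(J_\pm)}\:\le\:\Phi(J)-\sum_\pm\Phi(J_\pm)\:.
\end{equation*}
We sum over all $J\in\mathscr D$ with $|J|>1$. The right side telescopes to $\Phi([0,L))$. On the left we use $\log x\ge1-1/x$, which gives
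\begin{equation*}
\log\frac{1+r}{1+\frac34r}\ge\frac r{4(1+r)}\ge\frac18\min\{1,r\}\:.\qedhere
\end{equation*}
\end{proof}

Now let $d,M,L$ and $E$ be as in Theorem \ref{thm2}. We may assume that $E$ is a Borel set. We apply the above construction to each section
\begin{equation*}
E_s:=\{x\in[0,L):(x,e^s)\in E\}\:,\qquad 0\le s\le M\:,
\end{equation*}
and denote the resulting objects by $u_s(J)$, $r_s(J)$ and $f_{s,J}$. They are obtained from $\one_E$ and the numbers $u_s(J)$ by finitely many arithmetic operations, so they depend measurably on $s$. We abbreviate
\begin{equation*}
b_s(J):=|E_s\cap J|\,\min\{1,r_s(J)\}\:.
\end{equation*}
For $0\le j,j'<M$, we have $1\le L_{j+j'}\le200e^d<L$.

\begin{lemma}\label{onescale}
Let $0\le j,j'<M$, and let $J\in\mathscr D$ have length $L_{j+j'}$. Then
\begin{equation*}
\int_{I_j}\int_{I_{j'}}|E_s\cap E_{s'}\cap J|\:ds'\:ds\:\lesssim\:\int_{I_j}b_s(J)\:ds+\int_{I_{j'}}b_{s'}(J)\:ds'\:.
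\end{equation*}
\end{lemma}

\begin{proof}
We drop $J$ from the notation $u_s(J)$, $r_s(J)$. When $u_s>0$, write
\begin{equation*}
f_{s,J}(x_J+|J|x)=\one_{[0,1)}(x)+h_s(x)\:.
\end{equation*}
By Lemma \ref{weights}, $\|h_s\|^2_{\dot H^{-1/4}}\lesssim r_s$. Since $\one_{[0,1)}\in\dot H^{1/4}$, there is an absolute constant $r_*\in(0,1]$ such that
\begin{equation}\label{cross}
\left|\int_\R h_s(x)\,\one_{[0,1)}(x+\tau)\:dx\right|\le\frac15\quad\text{for all }\tau\in\R\:,\quad\text{whenever } r_s\le r_*\:.
\end{equation}

If $r_s>r_*$, then $|E_s\cap E_{s'}\cap J|\le|E_s\cap J|\le b_s(J)/r_*$, and the same holds with $s'$ in place of $s$. It thus remains to estimate the integral over $\Sigma\times\Sigma'$, where
\begin{equation*}
\Sigma:=\{s\in I_j:r_s\le r_*\}\:,\qquad\Sigma':=\{s'\in I_{j'}:r_{s'}\le r_*\}\:.
\end{equation*}
By monotone convergence, we may replace $\Sigma$ and $\Sigma'$ by subsets on which $\|h_s\|_2$ is bounded. Define
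\begin{equation*}
F_0(s,x)=\one_\Sigma(s)\sqrt{u_s}\,\one_{[0,1)}(x)\:,\qquad F_1(s,x)=\one_\Sigma(s)\sqrt{u_s}\,h_s(x)\:,
\end{equation*}
and define $G_0,G_1$ in the same way from $\Sigma'$.

The integrand of $\mathscr B(F_0+F_1,G_0+G_1)$ vanishes unless both of the points
\begin{equation*}
\left(x_J+|J|x,\:e^s\right)\quad\text{and}\quad\left(x_J+|J|x+D(s,s'),\:e^{s'}\right)
\end{equation*}
belong to $E$. By (\ref{essind}), this happens only on a null set of $(x,s,s')$. Hence
\begin{equation*}
\mathscr B(F_0,G_0)+\mathscr B(F_1,G_0)+\mathscr B(F_0,G_1)=-\mathscr B(F_1,G_1)\:.
\end{equation*}
We have $\int\one_{[0,1)}(x)\one_{[0,1)}(x+\theta)\,dx=1-\theta\ge9/10$. Using this and (\ref{cross}) on the left, and Lemma \ref{oscillatory} on the right, we obtain
\begin{equation*}
\frac12\int_\Sigma\int_{\Sigma'}\sqrt{u_su_{s'}}\:ds'\:ds\:\le\:|\mathscr B(F_1,G_1)|\:\lesssim\:\int_\Sigma u_sr_s\:ds+\int_{\Sigma'}u_{s'}r_{s'}\:ds'\:.
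\end{equation*}
Finally, $|E_s\cap E_{s'}\cap J|\le|J|\sqrt{u_su_{s'}}$, and $|J|u_sr_s=b_s(J)$ when $r_s\le r_*$. Multiplying the last display by $|J|$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\delta=(LM)^{-1}\int_0^M|E_s|\,ds$ be the quantity to be estimated. We sum the inequality of Lemma \ref{onescale} over all $J$ of length $L_{j+j'}$, and then over $j$ and $j'$. Since $e>2$, we have $L_{i+2}>L_i$. So for a fixed $j$, each length occurs for at most two values of $j'$, and vice versa. By Lemma \ref{packing} and the concavity of $x\log(1/x)$,
\begin{align*}
\int_0^M\!\!\int_0^M|E_s\cap E_{s'}|\:ds'\:ds&\lesssim\int_0^M\sum_{J\in\mathscr D,\:|J|<L}b_s(J)\:ds\\
&\lesssim\int_0^M|E_s|\log\frac L{|E_s|}\:ds\:\le\: LM\,\delta\log\frac1\delta\:.
\end{align*}
On the other hand, by the Cauchy-Schwarz inequality,
\begin{equation*}
\int_0^M\!\!\int_0^M|E_s\cap E_{s'}|\:ds'\:ds=\int_0^L\left(\int_0^M\one_E(x,e^s)\:ds\right)^2dx\ge LM^2\delta^2\:.
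\end{equation*}
Thus either $\delta\le1/M$, or $M\delta\lesssim\log(1/\delta)\le\log M$. In both cases $\delta\lesssim(\log d)/d$.
\end{proof}

\section{Results for arbitrary colourings}

Until the end of the proof of Theorem \ref{thm3}, the distance $d>0$ is arbitrary. We first examine the effect of small dilations on measures on $\Gamma$.

\begin{lemma}\label{rigidity}
Let $\mu$ be a positive measure on $\Gamma$ with $\mu(\Gamma_c)=0$ and $\mu\perp m$. Then for every $\eps>0$,
\begin{equation*}
\inf_{\nu\in\PP_\eps}\left\|\int\sqrt{\mu^s}\:d\nu(s)\right\|_{\mathcal K}=0\:.
\end{equation*}
\end{lemma}

\begin{proof}
Apply Lemma \ref{averaging} to the vector $\sqrt\mu$ and the representation of $\R$ on $\mathcal K$ by dilations. We must show that the continuous vector which it provides is zero.

This vector is the limit of a sequence of convex combinations of the $\sqrt{\mu^s}$, involving countably many values $s_1,s_2,\dots$ of $s$. Hence it has the form $\sqrt{\mu_*}$, for a positive measure $\mu_*\ll\sum_i2^{-i}\mu^{s_i}$. In particular, $\mu_*(\Gamma_c)=0$ and $\mu_*\perp m$. The map $s\mapsto\sqrt{\mu_*^s}$ is continuous, so by (\ref{variation}) the function $s\mapsto\widehat{\mu_*}(e^{-s}x)$ is continuous for every $x$. In other words, $\widehat{\mu_*}$ is continuous on $\R\setminus\{0\}$.

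Next, consider the representation $V_xf(\gamma)=\gamma(x)f(\gamma)$ on $L^2(\mu_*)$. The spectral measure of $f$ is $|f|^2\mu_*$, which gives no mass to $\Gamma_c$. So there are no non-zero continuous vectors. By Lemma \ref{averaging}, there exist $\nu_i\in\PP_{1/i}$ with $\|V(\nu_i)1\|\to0$. For $x\ne0$ we get
\begin{equation*}
\widehat{\mu_*}(x)=\lim_{i\to\infty}\int\widehat{\mu_*}(x+h)\:d\nu_i(h)=\lim_{i\to\infty}\langle V_xV(\nu_i)1,1\rangle=0\:.
\end{equation*}
Therefore $\mu_*$ is a multiple of $m$. As $\mu_*\perp m$, it is zero.
\end{proof}

The following lemma is the heart of the transference.

\begin{lemma}\label{vanishing}
Let $\pi$ be a unitary representation of $B$ on a Hilbert space $\Hi$, with no non-zero continuous vectors. Let $w\in\Hi$, and suppose that $\phi(t)=\langle\pi(g_t)w,w\rangle$ is continuous on $(-d,d)$. Then $\phi\equiv0$.
\end{lemma}

\begin{proof}
We may assume that $\|w\|\le1$. Put $T_x=\pi(x,1)$ and $U_s=\pi(0,e^s)$. Then
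\begin{equation*}
U_sT_xU_{-s}=T_{e^sx}\:,\qquad\pi(g_t)=T_{D(0,t)}U_t\:.
\end{equation*}
Spectral measures will refer to $(T_x)$, so that $\mu_{U_sv}=(\mu_v)^s$. The Lebesgue decomposition gives an orthogonal splitting $\Hi=\Hi_1\oplus\Hi_2\oplus\Hi_3$, where
\begin{align*}
\Hi_1&=\{v:\mu_v\text{ is carried by }\Gamma_c\}\:,\\
\Hi_2&=\{v:\mu_v\ll m\}\:,\\
\Hi_3&=\{v:\mu_v(\Gamma_c)=0\text{ and }\mu_v\perp m\}\:.
\end{align*}
The dilations preserve $m$ and $\Gamma_c$, so each $\Hi_i$ is invariant under $B$. Writing $w=w_1+w_2+w_3$, we thus have $\phi=\phi_1+\phi_2+\phi_3$, with $\phi_i(t)=\langle\pi(g_t)w_i,w_i\rangle$.

Fix $t\in(-d,d)$ and $\eta\in(0,1)$. Let $0<\eps<(d-|t|)/2$. For $\nu\in\PP_\eps$, set
\begin{align*}
\Lambda_i(\nu)&:=\iint\phi_i(t+s'-s)\:d\nu(s)\:d\nu(s')\\
&\phantom{:}=\iint\left\langle T_{D(s,t+s')}U_{t+s'}w_i,\:U_sw_i\right\rangle\:d\nu(s)\:d\nu(s')\:.
\end{align*}
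The second expression is obtained by applying $U_s$ to both entries of the inner product. We now fix $\eps$ so small that, for all $\nu\in\PP_\eps$,
\begin{align}
&|\phi(t)-\Lambda_1(\nu)-\Lambda_2(\nu)-\Lambda_3(\nu)|\le\eta\:,\label{choice1}\\
&\left|\Lambda_1(\nu)-\left\langle T_{D(0,t)}U_tU(\nu)w_1,\:U(\nu)w_1\right\rangle\right|\le\eta\:.\label{choice2}
\end{align}
The first is possible because $\phi$ is continuous. The second is possible because $D$ is continuous, $w_1$ is continuous for $(T_x)$, and
\begin{equation*}
\|(T_x-T_{x'})U_{t+s'}w_1\|=\|T_{e^{-t-s'}(x-x')}w_1-w_1\|\:.
\end{equation*}
We shall take $\nu=\nu_1*\nu_2*\nu_3$, where $\nu_i\in\PP_{\eps/3}$ is chosen to make $\Lambda_i(\nu)$ small whatever the other two factors are.

\medskip
\noindent\emph{The term $\Lambda_1$.} Apply Lemma \ref{averaging} to $(U_s)$ and $w_1$. The vector that it provides is continuous for $(U_s)$. It lies in $\Hi_1$, so it is also continuous for $(T_x)$. It is therefore continuous for $B$, and so it is zero. Hence there is $\nu_1\in\PP_{\eps/3}$ with $\|U(\nu_1)w_1\|\le\eta$. Then $\|U(\nu)w_1\|\le\eta$ as well, and (\ref{choice2}) gives $|\Lambda_1(\nu)|\le2\eta$.

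\medskip
\noindent\emph{The term $\Lambda_2$.} Apply to $w_2$ the spectral projection of the set $\{d\mu_{w_2}/dm\le\kappa\}$, with $\kappa$ large. We obtain a vector $w_2'$ with $\|w_2-w_2'\|\le\eta$ and $\mu_{w_2'}\le\kappa m$. Replacing $w_2$ by $w_2'$ changes $\Lambda_2(\nu)$ by at most $2\eta$. All the vectors $U_sw_2'$ have spectral measure at most $\kappa m$.

For $\gamma\in\Gamma$, let $K_\gamma$ be the integral operator on $L^2(\nu)$ with kernel $\gamma(D(s,t+s'))$. Its norm is the same on $\C^k$-valued functions. We apply (\ref{fibres}), with $\lambda=m$, to the finitely many vectors $U_sw_2'$ and $U_{t+s'}w_2'$ that occur, and find
\begin{equation*}
|\Lambda_2(\nu)|\le2\eta+\kappa\int_\Gamma\|K_\gamma\|\:dm(\gamma)\:.
\end{equation*}
Now $\|K_\gamma\|^4\le\operatorname{tr}\big((K_\gamma K_\gamma^*)^2\big)=\int\gamma(H)\,d\nu^{\otimes4}$, where
\begin{align*}
H(s_1,s_2,s_1',s_2')&=D(s_1,t+s_1')-D(s_2,t+s_1')\\
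&\qquad+D(s_2,t+s_2')-D(s_1,t+s_2')\\
&=\int_{s_1}^{s_2}\int_{s_1'}^{s_2'}(\partial_s\partial_{s'}D)(s,t+s')\:ds'\:ds\:.
\end{align*}
By (\ref{mixed}), $H$ vanishes only if $s_1=s_2$ or $s_1'=s_2'$. Since $\widehat m=\one_{\{0\}}$, it follows that
\begin{equation*}
\int_\Gamma\|K_\gamma\|^4\:dm(\gamma)\le\nu^{\otimes4}\{H=0\}\le2\max_s\nu(\{s\})\le2\max_s\nu_2(\{s\})\:.
\end{equation*}
Taking $\nu_2$ uniform on sufficiently many points, we get $|\Lambda_2(\nu)|\le3\eta$.

\medskip
\noindent\emph{The term $\Lambda_3$.} Let $\mu=\mu_{w_3}$. By Lemma \ref{rigidity}, there is $\nu_3\in\PP_{\eps/3}$ with $\|\int\sqrt{\mu^s}\,d\nu_3(s)\|_{\mathcal K}\le\eta$. The dilations act unitarily on $\mathcal K$, so the same bound holds for $\nu$ and for its translate by $t$. By (\ref{hellinger}),
\begin{equation*}
|\Lambda_3(\nu)|\le\left\langle\int\sqrt{\mu^{t+s'}}\:d\nu(s'),\:\int\sqrt{\mu^s}\:d\nu(s)\right\rangle_{\mathcal K}\le\eta^2\le\eta\:.
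\end{equation*}

Inserting the three bounds in (\ref{choice1}), we get $|\phi(t)|\le7\eta$. As $\eta$ is arbitrary, $\phi(t)=0$.
\end{proof}

We use this to pass from invariant random independent sets to measurable ones.

\begin{lemma}\label{random}
Let $B$, as a discrete group, act by measure preserving transformations on a probability space $(\Omega,\mathbb P)$. Let $\pi(g)v(\omega)=v(g^{-1}\omega)$, and let $P$ be the orthogonal projection of $L^2(\Omega)$ onto the continuous vectors of $\pi$. Suppose that $0\le v\le1$ and that $\langle\pi(g_t)v,v\rangle=0$ for all $|t|<d$. Then there is a jointly measurable $F:B\times\Omega\to[0,1]$ such that
\begin{enumerate}
\item[(i)] $F(z,\cdot)=\pi(z)Pv$ almost surely, for every $z\in B$;
\item[(ii)] for almost every $\omega$, the set $\{z\in B:F(z,\omega)>0\}$ is essentially independent.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\min\{1,\max\{0,\operatorname{Re}Pv\}\}$ is a continuous vector, being a Lipschitz function of $Pv$. It is at least as close to $v$ as $Pv$ is, and so it equals $Pv$. Thus $0\le Pv\le1$.

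Put $w=v-Pv$. The range and the kernel of $P$ are invariant, so
\begin{equation*}
\langle\pi(g_t)w,w\rangle=-\langle\pi(g_t)Pv,Pv\rangle\:,\qquad|t|<d\:.
\end{equation*}
The right side is continuous in $t$. By Lemma \ref{vanishing}, applied to the kernel of $P$, both sides vanish.

The map $z\mapsto\pi(z)Pv$ is continuous from $B$ to $L^2(\Omega)$. For each $i\ge1$, it is therefore uniformly within $2^{-i}$ of a map that is constant on the pieces of a countable Borel partition of $B$ and takes its values in the orbit of $Pv$. Represent this map by a jointly measurable function $F_i:B\times\Omega\to[0,1]$. For fixed $z$, the functions $F_i(z,\cdot)$ converge almost surely to $\pi(z)Pv$. Hence $F=\limsup_iF_i$ satisfies (i). For all $z\in B$ and $|t|<d$, we then have
\begin{equation*}
\int_\Omega F(zg_t,\omega)\,F(z,\omega)\:d\mathbb P(\omega)=\langle\pi(g_t)Pv,Pv\rangle=0\:.
\end{equation*}
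The integrand is non-negative, so (ii) follows from Fubini's theorem and (\ref{essind}).
\end{proof}

The group $B$ is solvable, and hence amenable as a discrete group. This means that every action of $B$ by continuous affine maps on a non-empty compact convex set has a fixed point.

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose that $\chi(\HH^2,d)\le k$. The set $\Omega\subset\{1,\dots,k\}^B$ of proper colourings is then non-empty and compact. The group $B$ acts on it by the homeomorphisms $(g\omega)(z)=\omega(g^{-1}z)$. By amenability, there is an invariant Radon probability measure $\mathbb P$ on $\Omega$.

Let $v_i$ be the indicator function of $\{\omega:\omega(o)=i\}$. Then $\pi(g)v_i$ is the indicator function of $\{\omega:\omega(g)=i\}$. Since $g_t$ is at distance $d$ from $o$, we have $\langle\pi(g_t)v_i,v_i\rangle=0$. Let $F^{(i)}$ be the function associated with $v_i$ by Lemma \ref{random}. As $\sum_iPv_i=P1=1$, we have $\sum_iF^{(i)}=1$ almost everywhere on $B\times\Omega$. So for almost every $\omega$, the $k$ sets $\{z:F^{(i)}(z,\omega)>0\}$ are essentially independent and cover $\HH^2$ up to a null set. We add this null set to one of them.

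Conversely, let $E_1,\dots,E_k$ be essentially independent sets that cover $\HH^2$, and let $V\subset\HH^2$ be finite. For each edge $(z,z')$ in $V$, the map $g\mapsto(gz,gz')$ is a diffeomorphism from $PSL(2,\R)$ onto $\mathscr M_d$. Hence for almost every $g\in PSL(2,\R)$, no edge of $gV$ has both its ends in the same $E_i$. Thus $V$ is $k$-colourable, and the de Bruijn-Erd\H os theorem gives $\chi(\HH^2,d)\le k$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm1}]
Let $k=\chi(\HH^2,d)$, with $d\ge d_0$. By Theorem \ref{thm3}, the plane is covered by $k$ essentially independent sets. Adding up the estimates of Theorem \ref{thm2} for these sets, we get $1\le Ck(\log d)/d$. Since $\HH^2$ embeds isometrically in $S$,
\begin{equation*}
\chi(S,d)\ge k\ge\frac d{C\log d}\:.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The upper bound is contained in Theorem \ref{thm1}, and for the lower bound we may take $S=\HH^2$. Let $k=\chi_f(\HH^2,d)$. By the definition of the fractional chromatic number, every finite set $V\subset B$ carries a random independent subset that contains each point of $V$ with probability at least $1/k$.

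Let $\Omega\subset\{0,1\}^B$ be the compact space of all independent sets. Consider the Radon probability measures on $\Omega$ under which every point of $B$ is contained in the random set with probability at least $1/k$. They form a convex, weak-$*$ compact, $B$-invariant family, which is non-empty by the finite intersection property. Let $\mathbb P$ be a fixed point.

Apply Lemma \ref{random} to $v(\omega)=\omega(o)$. As $P1=1$, we have $\int F(z,\omega)\,d\mathbb P(\omega)=\int v\,d\mathbb P\ge1/k$ for every $z$. Since $F\le\one_{\{F>0\}}$, Theorem \ref{thm2} yields
\begin{equation*}
\frac1k\le\int_\Omega\frac1{LM}\int_0^M\!\!\int_0^LF\big((x,e^s),\omega\big)\:dx\:ds\:d\mathbb P(\omega)\le C\,\frac{\log d}d\:.\qedhere
\end{equation*}
\end{proof}

\section{Concluding remarks}
We close with some questions that our results leave open.
\begin{enumerate}
\item Theorem \ref{thm1} determines $\chi(\HH^2,d)$ up to a constant factor. We do not know whether $\chi(\HH^2,d)(\log d)/d$ has a limit.

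\medskip

\item Theorem \ref{thm3} does not assert that $\chi(\HH^2,d)=\chi_m(\HH^2,d)$, because an essentially independent set may still contain a null set of edges. It would be interesting to know whether the two numbers can differ.

\medskip

\item By compactness, the lower bound is witnessed by finite sets of points. Our proof does not exhibit such sets, and it gives no estimate of their size.

\medskip

\item Every Riemannian symmetric space of noncompact type contains a totally geodesic plane of constant negative curvature. Its chromatic number is therefore at least a constant multiple of $d/\log d$ for large $d$. We do not know the correct order of growth in higher rank.
\end{enumerate}

\end{document}
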